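# Sets avoiding squares modulo a squarefree integer: the exponent 7/8

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m$ be squarefree and let $A\subset\mathbb Z_m$ be such that $A-A$ contains no non-zero square. We prove that $|A|\ll_\varepsilon m^{7/8+\varepsilon}$, with no restriction on the number of prime factors of $m$ or on their residues modulo 4.

## 1. Introduction

Say that $A\subset\mathbb Z_m$ *avoids squares* if $A-A$ contains no non-zero square of $\mathbb Z_m$. Let $m$ be squarefree with $n$ odd prime factors. The following bounds for such sets are known.

* Matolcsi and Ruzsa (see [FG, G]) proved $|A|\le m^{1/2}$ when every prime factor of $m$ is $1 \bmod 4$, and $|A|\le m\exp(-c\sqrt{\log m})$ in general.
* Gabdullin [G] proved $|A|\le m^{1/2}(3n)^{3n/2}$ and deduced $|A|\le m\exp(-c\log m/\log\log m)$.
* Ford and Gabdullin [FG] proved $|A|\le m^{1/2}q^{-1/2}(10\omega(m))^{2\omega(m)}$. Here $q$ is the least prime factor $3\bmod 4$ if the number of such factors is odd, and $q=1$ otherwise.

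None of these gives a power saving when $m$ is the product of the first $n$ primes $3\bmod 4$, since then $n^n=m^{1-o(1)}$.

Bounds for square-difference-free sets of integers also apply to $A$. Those of Green–Sawhney [GS] and Fan–Lott [FL] save less than a power. A recent preprint of OpenAI [O] obtains a power saving for integers, and hence $|A|\ll m^{1-c}$. Its parameters give $c<(24!)^{-161}<10^{-3800}$. To my knowledge this is the best previous bound valid for all squarefree $m$.

**Theorem 1.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, if $m$ is squarefree with $n$ odd prime factors and $A\subset \mathbb Z_m$ avoids squares, then*
$$|A|\le \min\left\{C_\varepsilon\, m^{7/8+\varepsilon},\ \ m^{1/2}(2n)^n\right\}.$$

The first bound is the main result. The second, in which $0^0=1$, is a short refinement of Gabdullin's argument and is proved in Section 5. We do not obtain $m^{1/2+o(1)}$ for all squarefree $m$, and we claim nothing about the integer problem.

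Write $\chi=\chi_p$ for the Legendre symbol. For odd primes $p_i$, call $A\subset\prod_{i=1}^n\mathbb F_{p_i}$ *free* if there are no distinct $a,b\in A$ with $b_i-a_i$ a square (possibly zero) for every $i$.

**Theorem 2.** *Given $\varepsilon>0$ and $M\ge1$, there is $P$ with the following property. If $p_1,\dots,p_n\ge P$ are primes, none occurring more than $M$ times, then every free $A\subset\prod\mathbb F_{p_i}$ has $|A|\le(p_1\cdots p_n)^{7/8+\varepsilon}$.*

The first bound of Theorem 1 follows by splitting $A$ according to its residues modulo the prime factors of $m$ below $P$. There are $O_\varepsilon(1)$ classes, and each is free in the remaining coordinates.

**Corollary 3.** *If every prime divides $m$ to a power at most $M$, and $A\subset\mathbb Z_m$ avoids squares, then $|A|\ll_{M,\varepsilon}m^{15/16+\varepsilon}$.*

*Proof.* Fix the residues modulo all $p^e\,\|\,m$ with $p<P$. For the other $p^e\,\|\,m$, write residues in base $p$ and fix the coefficients of odd powers of $p$. In each class the remaining digits form a free set, because $p^{2j}u$ is a square modulo $p^e$ whenever $\chi_p(u)=1$. Apply Theorem 2 and use $\lfloor e/2\rfloor+\frac78\lceil e/2\rceil\le\frac{15}{16}e$. ∎

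**Method and credit.** From [O] we take the idea of a reflection-positive weight on tuples that almost forces a square difference, with the exceptions removed by inclusion–exclusion. We also borrow its product index set with a majority rule, and its exponential interaction weight, used in Lemma 9. Lemma 4 is the classical chessboard estimate [FILS, CL].

In [O], positivity is obtained by making whole blocks of variables share short lists of values, and the saving is divided by the length of the tuple. Our weight is new, and its saving does not depend on that length. It identifies only the variables in a minimum vertex separator, and compensates by adding auxiliary summation variables. The use of graph-indexed sums, minimum separators and intersection terms comes from sum-of-squares lower bounds for planted clique [BHK]; see [KY] for Paley graphs.

No theorem of [O] or [BHK] is used. The one deep input is Weil's bound [IK, Theorem 11.23]: if $F\in\mathbb F_p[y]$ is non-constant and squarefree, then $|\sum_y\chi(F(y))|\le(\deg F-1)\sqrt p$.

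## 2. Reduction to a weight on one field

### Reflection positivity

Let $V=(\mathbb Z/6)^\ell$ and $d=|V|=6^\ell$. Put $v_0=(0,\dots,0)$ and $v_1=(2,\dots,2)$. Each $b\in\{1,\dots,\ell\}$ and $j\in\mathbb Z/6$ define a *wall* $(H,\theta)$, where
$$H=\{v: v_b\in\{j,j+1,j+2\}\}$$
and $\theta$ is the involution replacing $v_b$ by $2j-1-v_b$. Thus $V=H\sqcup\theta H$.

Let $\Omega$ be a finite set. Given a wall, identify an element of $\Omega^V$ with the pair $(x,x')\in\Omega^H\times\Omega^H$, where $x_v$ is its value at $v$ and $x'_v$ is its value at $\theta v$. A function $\nu:\Omega^V\to\mathbb R$ then becomes a square matrix. Call $\nu$ *reflection positive* if this matrix is symmetric and positive semidefinite for every wall. We do not require $\nu\ge0$ pointwise.

For real functions $f_v,f$ on $\Omega$, put
$$T\big((f_v)_{v\in V}\big)=\sum_{x\in\Omega^V}\nu(x)\prod_vf_v(x_v),\qquad \|f\|_\nu=T(f,\dots,f)^{1/d}.$$
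Reflection positivity ensures $T(f,\dots,f)\ge0$.

**Lemma 4.** *If $\nu$ is reflection positive, then $|T((f_v))|\le\prod_v\|f_v\|_\nu$.*

*Proof.* Fix $\delta>0$. Among all families $g=(g_v)$ with members in $\{f_u:u\in V\}$, maximize
$$\Phi(g)=|T(g)|\Big/\prod_v(\|g_v\|_\nu+\delta).$$
Let $g^H$ be the $\theta$-invariant family agreeing with $g$ on $H$. Cauchy–Schwarz gives $\Phi(g)^2\le\Phi(g^H)\Phi(g^{\theta H})$, so $g^H$ is a maximizer whenever $g$ is.

Applying this with $j=0,4,0$ in turn makes $g_v$ independent of $v_b$. Doing so for every $b$ gives a constant maximizer, for which $\Phi\le1$. Let $\delta\to0$. ∎

**Proposition 5.** *Fix an integer $s\ge1$ and $7/8<\tau<1$, and let $\ell=4s$. For every sufficiently large prime $p$ there is a reflection-positive $\nu_p:\mathbb F_p^V\to\mathbb R$, invariant under adding a constant to all coordinates, such that:*

*(a) if $\nu_p(x)\ne0$ and $x$ takes each value fewer than $2^s$ times, then $\chi(x_{v_1}-x_{v_0})=1$;*

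*(b) $\nu_p(y,\dots,y)\le p^{\tau d}$ for all $y\in\mathbb F_p$;*

*(c) $\sum_x\nu_p(x)\gg_{s,\tau}p^d$.*

This is proved in Sections 3 and 4.

### Proof of Theorem 2

We may assume $\varepsilon<1/8$. Put $\eta=\varepsilon/3$ and $\tau=7/8+\eta$, and choose $k=2^s\ge3/\eta$. Take $P$ so large that Proposition 5 applies for $p\ge P$, with $\sum_x\nu_p(x)\ge p^{(1-\eta)d}$, and that
$$M\,2^{2^d}\sum_{p\ge P}p^{-2}\le\tfrac12 .$$
On $\Omega=\prod\mathbb F_{p_i}$ use the product weight $\nu=\bigotimes\nu_{p_i}$. Its matrices are Kronecker products, so it is reflection positive.

We claim that every free set satisfies
$$\|1_A\|_\nu\le\prod_i p_i^{\tau+\eta}. \tag{1}$$
We use induction on $n$, the case $n=0$ being trivial. Suppose that $n\ge1$ and (1) fails for $A$. Let $A'\subset A$ be obtained by prescribing the coordinates in a non-empty set $I$. Then $A'$ is free in the other coordinates. By (b) and the induction hypothesis,
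$$\|1_{A'}\|_\nu\le\prod_{i\in I}p_i^{\tau}\prod_{i\notin I}p_i^{\tau+\eta}\le\|1_A\|_\nu\prod_{i\in I}p_i^{-\eta}. \tag{2}$$

For $U\subset V$, let $e_U(x)$ be the indicator that $x$ is constant on $U$, and let $\rho=\prod_{|U|=k}(1-e_U)$. By (a) and freeness,
$$\sum_{(a_v)\in A^V}\ \prod_{i=1}^n(\nu_{p_i}\rho)\big((a_{v,i})_{v\in V}\big)=0, \tag{3}$$
since every summand vanishes.

Expanding and merging overlapping sets shows that $\rho-1$ is a sum of at most $2^{2^d}$ terms $\pm e_{U_1}\cdots e_{U_r}$. Here $r\ge1$ and the $U_j$ are disjoint and of size at least $k$. Split such a term into $p_i^r$ terms by specifying the value on each $U_j$. Each of these prescribes the $i$th coordinate of at least $rk$ of the $a_v$.

Insert these expansions in (3). Choosing $1$ for every $i$ gives $\|1_A\|_\nu^d$. Every other term is $\pm T((1_{A_v}))$, where each $A_v$ is $A$ with some coordinates prescribed. Bound these terms by Lemma 4 and (2). Since $p_i^{r-\eta rk}\le p_i^{-2}$, we obtain
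$$1\le\prod_i\left(1+2^{2^d}p_i^{-2}\right)-1\le e^{1/2}-1 .$$
This contradiction proves (1).

Finally, translation invariance and Lemma 4 give
$$\frac{|A|}{|\Omega|}\|1\|_\nu^d=T(1_A,1,\dots,1)\le\|1_A\|_\nu\|1\|_\nu^{d-1}.$$
As $\|1\|_\nu\ge|\Omega|^{1-\eta}$, it follows that $|A|\le|\Omega|^{\tau+2\eta}=|\Omega|^{7/8+\varepsilon}$. ∎

## 3. Character sums over graphs

From now on a *graph* is a finite simple graph with an orientation on each edge. Neighbours, paths and independent sets ignore the orientation. For $y:V(G)\to\mathbb F_p$ put
$$\chi_G(y)=\prod_{(u,u')\in E(G)}\chi(y_{u'}-y_u).$$

**Lemma 6.** *Let $G$ have at most $N$ vertices. Assign distinct values in $\mathbb F_p$ to all but $g$ of them, and suppose that none of these $g$ vertices is isolated. Then the sum $\Sigma$ of $\chi_G(y)$ over all injective extensions $y$ of the assignment is $O_N(p^{7g/8})$.*

*Proof.* Let $G_0$ be the subgraph induced on the $g$ unassigned vertices. We prove two bounds.

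*First bound: if $I$ is an independent set of $G_0$, then $\Sigma\ll p^{g-|I|/2}$.*

Fix the values outside $I$. The summand becomes $\pm\prod_{u\in I}\chi(F_u(y_u))$, with each $F_u$ non-constant and squarefree. Remove the condition that the $y_u$, $u\in I$, are mutually distinct by Möbius inversion over partitions of $I$. The sum for each partition factors over its blocks, and each factor omits $O_N(1)$ values. A singleton block contributes $O(\sqrt p)$ by Weil's bound. A block of size $j\ge2$ contributes at most $p\le p^{j/2}$. This proves the bound.

*Second bound: if $G_0$ contains vertex-disjoint stars, not necessarily induced, each with one or two leaves and with $\sigma$ leaves in all, then $\Sigma\ll p^{g-\sigma/4}$.*

Let $Y$ be the set of leaves and $U=V(G_0)\setminus Y$. For $u\in Y$ let $N_u$ be its set of neighbours in $U$, which contains the centre of its star. Let $x$ range over injective maps $U\to\mathbb F_p$ avoiding the assigned values, and put
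$$b_u(x,y)=1_{y\notin x(U)}\prod_{w\in N_u}\chi(y-x_w).$$
Every other factor or distinctness condition in $\Sigma$ involves only $U$ or only $Y$. So for some $|a(x)|\le1$,
$$|\Sigma|\le\sum_{y\in\mathbb F_p^Y}\Big|\sum_xa(x)\prod_{u\in Y}b_u(x,y_u)\Big|.$$
By Cauchy–Schwarz,
$$|\Sigma|^2\le p^\sigma\sum_{x,x'}\prod_{u\in Y}\Big|\sum_{y\in\mathbb F_p}b_u(x,y)b_u(x',y)\Big|.$$
By Weil's bound, the inner sum is $O(\sqrt p)$ unless $x(N_u)=x'(N_u)$ as sets. Suppose this equality holds for exactly $j$ leaves. Then the product is $O(p^{\sigma/2+j/2})$. Also, at least $j/2$ centres have their $x'$-value in $x(U)$, so there are $O(p^{2(g-\sigma)-j/2})$ such pairs $(x,x')$. Hence $|\Sigma|^2\ll p^{2g-\sigma/2}$.

*Combining the bounds.* Take a maximal family of disjoint three-vertex paths in $G_0$, with $g_3$ members. The remaining vertices induce $g_2$ disjoint edges and $g_1$ isolated vertices. We may take $\sigma=2g_3+g_2$ and $|I|=g_2+g_1$. Then
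$$g=3g_3+2g_2+g_1\le 6\cdot\frac\sigma4+2\cdot\frac{|I|}2,$$
so $\max(\sigma/4,|I|/2)\ge g/8$. ∎

## 4. Proof of Proposition 5

Put $t=p^\tau$, and fix an integer $N$ with
$$(\tau-\tfrac78)(N/2-d)\ge2d. \tag{4}$$
Implied constants in this section depend only on $s$ and $\tau$.

### 4.1 The support

For $w\in\mathbb Z/6$ put $w^+=w+2$ if $w$ is even and $w^+=w-2$ if $w$ is odd. This map commutes with each reflection $w\mapsto2j-1-w$, and neither $w^+$ nor $w^{++}$ equals $w$.

A *box* is a non-empty product set $B=B_1\times\dots\times B_\ell\subset V$. Write $B\Rightarrow B'$ if, for more than $\ell/2$ indices $b$, there is $w$ with $B_b=\{w\}$ and $B'_b=\{w^+\}$. This relation is invariant under every $\theta$. It never holds in both directions, and it persists when the boxes are shrunk.

Let $\mathcal S$ be the set of $x\in\mathbb F_p^V$ such that

* every non-empty level set of $x$ is a box, and
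* $\chi(x(B')-x(B))=1$ for all level sets with $B\Rightarrow B'$.

Any weight supported on $\mathcal S$ satisfies (a). Indeed, a box with fewer than $2^s$ elements has fewer than $s$ non-singleton factors. So if the level sets $B\ni v_0$ and $B'\ni v_1$ are both this small, then $B_b=\{0\}$ and $B'_b=\{2\}$ for more than $2s$ indices, and $B\Rightarrow B'$.

### 4.2 Diagrams and halves

A *diagram* $D=(G,\iota)$ is a graph with a map $\iota:V\to V(G)$. Vertices in the image of $\iota$ are *real*, and the others are *auxiliary*. We require that no auxiliary vertex is isolated.

Write $|D|$ for the number of vertices and $r(D)$ for the number of real vertices. For $x\in\mathbb F_p^V$ put
$$[D](x)=t^{\,d-|D|}\sum_{\substack{y:V(G)\to\mathbb F_p\text{ injective}\\ y\circ\iota=x}}\chi_G(y).$$
This vanishes unless the level sets of $x$ are exactly the fibres of $\iota$. For $|D|\le N$, Lemma 6 gives
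$$[D](x)\ll t^{\,d-r(D)}\,p^{-(\tau-7/8)(|D|-r(D))}. \tag{5}$$

Let $\mathcal D$ be the finite set of isomorphism classes of diagrams with $|D|\le N$ whose non-empty fibres are boxes. Isomorphisms respect orientations and $\iota$. Our weight will be
$$\nu_p=1_{\mathcal S}\sum_{D\in\mathcal D}c(D)[D], \tag{6}$$
with positive coefficients $c(D)$ independent of $p$. It is translation invariant and satisfies (a). At a constant $x$ only diagrams with $r(D)=1$ contribute, so (5) gives $\nu_p(x)\ll t^{d-1}$. Thus (b) holds for large $p$. It remains to choose the coefficients so that reflection positivity and (c) hold.

Fix a wall $(H,\theta)$. For a diagram $E$ put $X=\iota(H)$, $Y=\iota(\theta H)$ and
$$K(E)=\{v\in H:\iota(v)\in Y\},\qquad K'(E)=\{v\in H:\iota(\theta v)\in X\}.$$

A *half* $L=(G,\iota,Z)$ consists of a graph, a map $\iota:H\to V(G)$, and an independent set $Z\subset V(G)$ called the *boundary*, such that

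* no vertex outside $\iota(H)$ is isolated, and
* the vertices of $Z\setminus\iota(H)$ can be matched to distinct neighbours.

Put $K(L)=\iota^{-1}(Z)$. Define a matrix, with rows $x\in\mathbb F_p^H$ and columns the injective maps $z:Z\to\mathbb F_p$, by
$$[L](x,z)=t^{(d+|Z|)/2-|L|}\sum_{\substack{y\text{ injective}\\ y\circ\iota=x,\ y|_Z=z}}\chi_G(y).$$

For halves $L,R$ with the same boundary, let $L*R$ be the diagram obtained by gluing them along $Z$, with $\iota(v)=\iota_L(v)$ and $\iota(\theta v)=\iota_R(v)$ for $v\in H$. A diagram isomorphic to some $L*L$ is a *double*. A *splitting* of $E$ is a representation of $E$ as $L*R$ together with a set $F$ of additional edges inside $Z$. For any splitting, $K(E)\subset K(L)$ and $K'(E)\subset K(R)$.

**Lemma 7.** *Every diagram has a splitting.*

*Proof.* Cover the vertices by sets $U_1\supset X$ and $U_2\supset Y$ with no edge between $U_1\setminus U_2$ and $U_2\setminus U_1$, choosing $Z=U_1\cap U_2$ as small as possible. Let $F$ consist of the edges inside $Z$. Let $L$ and $R$ be the graphs induced on $U_1$ and $U_2$, with $F$ removed.

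Let $Z_0\subset Z\setminus X$ have neighbourhood $N_0$ in $U_1\setminus Z$. Then $(U_1\setminus Z_0,\ U_2\cup N_0)$ is another admissible cover, with intersection $(Z\setminus Z_0)\cup N_0$. Hence $|N_0|\ge|Z_0|$, and Hall's theorem gives the required matching in $L$. Vertices of $U_1\setminus(X\cup Z)$ are auxiliary and keep all their edges, so they are not isolated. The same argument applies to $R$. ∎

**Lemma 8.** *Let $(L,R,F)$ be a splitting of $E$, where $|E|\le N$. Let $\Delta$ be the diagonal matrix with entries $\chi_F(z)=\pm1$. Then*
$$[E]=[L]\,\Delta\,[R]^{\mathsf T}+\sum_{E'}\lambda_{E'}[E'].$$
*The sum has $O(1)$ terms, and the scalars $\lambda_{E'}$ are $O(p^{-1/2})$. Each $E'$ is a diagram with $|E'|<|E|$, $K(E')\supset K(E)$ and $K'(E')\supset K'(E)$.*

*Proof.* An entry of $[L]\Delta[R]^{\mathsf T}$ is $t^{d-|E|}$ times a sum over pairs of injective labellings of $L$ and $R$ that agree on $Z$. Coincidences of values define a partial matching between $V(L)\setminus Z$ and $V(R)\setminus Z$. The empty matching contributes $[E]$.

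For a matching with $j\ge1$ pairs, merge each pair of vertices. This creates no loops. Two parallel edges contribute a constant sign, and we delete both. Then delete the auxiliary vertices that have become isolated, say $i$ of them. Summing over their values gives a constant factor at most $p^i$. What remains is a diagram $E'$ with $|E'|=|E|-j-i$ and the stated inclusions. Its coefficient has absolute value at most $t^{-j}(p/t)^i$.

We claim $i\le2j$. At most $j$ of the deleted vertices are merged vertices. An unmerged vertex outside $Z$ loses no edge. An auxiliary vertex in $Z$ can become isolated only if its matched neighbour in $L$ was merged, and this happens for at most $j$ of them.

The coefficient is therefore at most $p^{(2-3\tau)j}\le p^{-1/2}$ in absolute value. ∎

### 4.3 The coefficients

**Lemma 9.** *There is a positive function $h$ on diagrams, independent of $p$ and of the wall, such that:*

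*(i) $h(G,\iota\circ\theta)=h(G,\iota)$ for every $\theta$;*

*(ii) deleting edges strictly increases $h$;*

*(iii) for every wall and all halves $L,R$ with a common boundary and at most $N$ vertices each,*
$$h(L*L)+h(R*R)\ge2h(L*R),$$
*with equality only if $L*R$ is a double.*

*Proof.* We first construct a positive function $W$ on $\{1,\dots,N\}^V$ whose matrix is symmetric and positive definite at every wall. For $w,w'\in\mathbb Z/6$ at cyclic distance $0,1,2,3$, let $\kappa_0(w,w')$ be $6,2,0,1$ respectively. Put $\kappa(u,v)=\prod_b\kappa_0(u_b,v_b)$ and
$$W(x)=\exp\Big(\sum_{\{u,v\}\subset V,\ u\ne v}\kappa(u,v)1_{x_u=x_v}\Big).$$
This is invariant under every $\theta$.

The matrix $(\kappa(u,\theta v))_{u,v\in H}$ is the Kronecker product of $\ell-1$ copies of the strictly diagonally dominant matrix $\kappa_0$ with
$$\begin{pmatrix}2&0&1\\0&1&0\\1&0&2\end{pmatrix}.$$
So it is positive definite. Consequently $W(x,x')=a(x)a(x')\exp\langle\xi(x),\xi(x')\rangle$, where $a>0$, the vectors $\xi(x)=(1_{x_u=i})_{u,i}$ are distinct, and $\langle\cdot,\cdot\rangle$ is a positive definite inner product. After rescaling rows and columns, this is a Gaussian kernel on distinct points, which is positive definite.

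Choose algebraically independent numbers $\alpha_i,\beta_{ij}\in(0,1)$ for $1\le i,j\le N$, and put
$$h(G,\iota)=\sum_{y:V(G)\to\{1,\dots,N\}}W(y\circ\iota)\prod_u\alpha_{y_u}\prod_{(u,u')\in E(G)}\beta_{y_uy_{u'}} .$$
Here $y$ need not be injective. Properties (i) and (ii) are clear.

For (iii), define
$$\phi_{L,z}(x)=\sum_{y\circ\iota_L=x,\ y|_Z=z}\ \prod_{u\notin Z}\alpha_{y_u}\prod_{(u,u')\in E(L)}\beta_{y_uy_{u'}} .$$
Then
$$h(L*L)+h(R*R)-2h(L*R)=\sum_z\Big(\prod_{u\in Z}\alpha_{z_u}\Big)(\phi_{L,z}-\phi_{R,z})^{\mathsf T}\,W\,(\phi_{L,z}-\phi_{R,z})\ge0 .$$
Equality forces $\phi_{L,z}(x)=\phi_{R,z}(x)$ for all $x,z$, as polynomials in the $\alpha_i$ and $\beta_{ij}$.

In that case take an injective labelling $y$ of $L$. Its monomial must also arise from a labelling $y'$ of $R$ with the same $x$ and $z$. The $\alpha$-factors show that $y^{-1}\circ y'$ is a bijection from $V(R)$ to $V(L)$. It fixes $Z$ and respects $\iota$, and the $\beta$-factors show that it is an isomorphism of oriented graphs. So $L*R\cong L*L$. ∎

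Let $\Lambda=1+2\max_{\mathcal D}h$, and put
$$\psi(D)=h(D)-\Lambda\, r(D),\qquad c(D)=e^{\mu\psi(D)}.$$
The constant $\mu>0$ is chosen below, independently of $p$ and of the wall. By Lemma 9(i), the matrix of $\nu_p$ is symmetric at every wall.

### 4.4 Positivity

Fix a wall and a real vector $f$ indexed by $\mathbb F_p^H$. Inner products and norms in this subsection are the standard Euclidean ones.

For $K\subset H$, define a function $J_K:\mathbb F_p^H\to\{0,1\}$ as follows. For a level set $B$ of $x$, let $\tilde B=B\cup\theta B$ if $B$ meets $K$, and $\tilde B=B$ otherwise. Set $J_K(x)=1$ exactly when all non-empty level sets are boxes and $\chi(x(B')-x(B))=1$ whenever $\tilde B\Rightarrow\tilde B'$. Enlarging boxes can only remove constraints, so
$$J_K\le J_{K'}\quad\text{if }K\subset K'. \tag{7}$$

Let $\mathcal L$ be the finite set of halves $L$, up to isomorphism, with $L*L\in\mathcal D$. Put
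$$q(L)=\big\|[L]^{\mathsf T}(J_{K(L)}f)\big\|^2,\qquad Q=\max_{L\in\mathcal L}c(L*L)\,q(L).$$
We shall prove that for large $p$, uniformly in $f$,
$$\langle f,\nu_pf\rangle\ge\tfrac13\,2^{-d^2}Q. \tag{8}$$
Implied constants in Steps 1–4 may depend on $\mu$.

**Step 1: changing the constraints.** A *variant* of $L$ is a half that differs from $L$ only in edges between vertices of $\iota(H)$. We claim that if $L\in\mathcal L$ and $K\subset K(L)$, then some variant $L'\in\mathcal L$ satisfies
$$\big\|[L]^{\mathsf T}(J_Kf)\big\|^2\le q(L')\le Q/c(L'*L'), \tag{9}$$
and that we may take $L'=L$ if $K=K(L)$.

By (7), $J_K=J_KJ_{K(L)}$. On the non-zero rows of $[L]$, the level sets of $x$ are fixed. There $J_K$ is a fixed product of factors $\frac12(1+\chi(x(B')-x(B)))$, hence an average of products of characters. Multiplying $[L]$ by one such character adds or deletes an edge, up to sign. If both endpoints lie in $Z$, it instead changes only the signs of columns. The triangle inequality now gives (9).

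**Step 2: a crude bound.** Let $E$ be any diagram with $|E|\le N$, and let $K\subset K(E)$ and $K'\subset K'(E)$. We claim that
$$\langle J_Kf,[E]J_{K'}f\rangle=
\begin{cases}O(Q/p)&\text{if }|E|>N/2,\\ O(Q)&\text{in all cases.}\end{cases} \tag{10}$$

For a partition $\pi$ of $H$ into boxes, let $L_\pi\in\mathcal L$ be the edgeless half whose vertices are the parts of $\pi$, all lying in the boundary. Then $q(L_\pi)$ is $t^{d-|\pi|}\ge1$ times the sum of $J_H(x)f(x)^2$ over those $x$ with level sets $\pi$. Summing over $\pi$ gives $\|J_Hf\|^2\ll Q$.

If $|E|>N/2$, then (4) and (5) show that all entries of $[E]$ are $O(p^{-d})$. The matrix has $p^{d/2}$ rows, so its operator norm is $O(p^{-d/2})$. With (7), this proves the first case.

If $|E|\le N/2$, use induction on $|E|$. We may assume that the fibres of $\iota$ restricted to $H$ and to $\theta H$ are boxes, since otherwise the form vanishes. Take a splitting of $E$, whose halves then lie in $\mathcal L$, and apply Lemma 8. The main term is $O(Q)$ by Cauchy–Schwarz and (9). The induction hypothesis covers the other terms.

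**Step 3: expanding the weight.** Let $D\in\mathcal D$, $K=K(D)$ and $K'=K'(D)$. On the support of $[D]$, the constraints defining $\mathcal S$ are of three kinds.

Constraints between two fibres that both meet $H$ give exactly $J_K(x)$. Indeed, if a fibre $B$ meets both sides, then $B$ and $(B\cap H)\cup\theta(B\cap H)$ differ only in their $b$th factors, neither of which is a singleton. Likewise, constraints between two fibres that both meet $\theta H$ give $J_{K'}(x')$. Imposing a constraint twice is harmless.

The remaining constraints, say $e(D)\le d^2$ of them, join a vertex of $X\setminus Y$ to a vertex of $Y\setminus X$. Expand their factors $\frac12(1+\chi)$ to obtain
$$\langle f,\nu_pf\rangle=\sum_{D\in\mathcal D}c(D)\,2^{-e(D)}\sum_\Gamma\pm\big\langle J_{K(D)}f,\,[D_\Gamma]\,J_{K'(D)}f\big\rangle. \tag{11}$$
Here $\Gamma$ ranges over the subsets of these $e(D)$ pairs. The diagram $D_\Gamma$ is obtained by deleting the edge on each pair of $\Gamma$ if there is one, and adding an edge otherwise. The sign is $+$ when $\Gamma=\varnothing$.

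Call a term *principal* if $\Gamma=\varnothing$ and $D$ is a double. If $D=L*L$, then $K(D)=K'(D)=K(L)$. By Lemma 8 and (10), the corresponding term of (11) equals
$$2^{-e(D)}c(D)q(L)+O(p^{-1/2}Q).$$
This holds for every representation $D=L*L$, in particular for a half attaining the maximum $Q$. So the principal terms contribute at least
$$2^{-d^2}Q-O(p^{-1/2}Q). \tag{12}$$

**Step 4: the other terms.** Non-principal terms with $|D|>N/2$ contribute $O(Q/p)$ by (10). For a non-principal term with $|D|\le N/2$, take a splitting $(L,R,F)$ of $D_\Gamma$, with boundary $Z$. By Lemma 8, (9) and (10), there are variants $L',R'$ such that
$$c(D)\,\big|\langle J_{K(D)}f,[D_\Gamma]J_{K'(D)}f\rangle\big|\le\frac{c(D)\,Q}{\sqrt{c(L'*L')\,c(R'*R')}}+O(p^{-1/2}Q). \tag{13}$$
We claim that
$$\psi(L'*L')+\psi(R'*R')>2\psi(D). \tag{14}$$

We have $r(L'*L')=2|X|-|Z\cap X|$ and $r(R'*R')=2|Y|-|Z\cap Y|$. Since $X\cap Y\subset Z$,
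$$r(L'*L')+r(R'*R')=2r(D)-|Z\cap(X\triangle Y)|. \tag{15}$$
If $Z$ meets $X\triangle Y$, then (14) follows from $\Lambda>2h(D)$.

Suppose instead that $Z$ does not meet $X\triangle Y$. Then $K(L)=K(D)$ and $K(R)=K'(D)$, so we take $L'=L$ and $R'=R$. Moreover, $D_\Gamma$ has no edge between $X\setminus Y$ and $Y\setminus X$. Hence passing from $D$ to $D_\Gamma$ only deleted edges, and $L*R$ is obtained from $D$ by deleting the edges on $\Gamma$ and $F$. Lemma 9 gives
$$2h(D)\le2h(L*R)\le h(L*L)+h(R*R).$$
Equality throughout would force $\Gamma=F=\varnothing$ and $D$ to be a double, making the term principal. So the inequality is strict, and (15) gives (14).

Over all walls there are only finitely many possible instances of (14), and the list does not depend on $p$, $f$ or $\mu$. They therefore hold with a common gap $\gamma>0$. The first term on the right of (13) is then at most $e^{-\mu\gamma/2}Q$. Choose $\mu$ so that
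$$|\mathcal D|\,e^{-\mu\gamma/2}\le\tfrac13\,2^{-d^2}.$$
Combining (11), (12) and (13) gives
$$\langle f,\nu_pf\rangle\ge\left(\tfrac23\,2^{-d^2}-O(p^{-1/2})\right)Q.$$
This proves (8) for large $p$. Hence $\nu_p$ is reflection positive.

**Step 5: the total mass.** Take $f=1$. Let $L_0$ be the edgeless half with vertex set $H$ and empty boundary. By (8),
$$\sum_x\nu_p(x)\gg q(L_0)=\Big(\sum_{x\in\mathbb F_p^H\text{ injective}}J_\varnothing(x)\Big)^2 .$$
Expand $J_\varnothing$ into characters. The constant term contributes $\gg p^{d/2}$ to the inner sum. Every other term contributes $O(p^{d/2-1/2})$, by Weil's bound in one variable. This proves (c) and completes the proof of Proposition 5. ∎

## 5. The second bound in Theorem 1

Every element of $\mathbb Z_2$ is a square. So reduction to the odd part of $m$ is injective on $A$, and its image avoids squares. We may therefore assume that $m$ is odd and $n\ge1$.

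Keep $n$ fixed and put $\Psi(u)=\prod_{p\mid u}2n\sqrt p$. We show by induction on $u\mid m$ that a set $A\subset\mathbb Z_u$ avoiding squares has $|A|\le\Psi(u)$. The case $u=1$ is trivial.

Suppose $u>1$ and $|A|>\Psi(u)$. For $v\mid u$ with $v>1$, let $n_v(x)$ count the elements of $A$ congruent to $x$ modulo $v$. By induction, $n_v(x)\le\Psi(u/v)\le|A|/\Psi(v)$.

Let $\chi_v=\prod_{p\mid v}\chi_p$. The eigenvalues of the circulant matrix $(\chi_v(x-y))$ are Gauss sums, so its norm is $\sqrt v$. Hence
$$\Big|\sum_{a,b\in A}\chi_v(a-b)\Big|\le\sqrt v\sum_xn_v(x)^2\le(2n)^{-\omega(v)}|A|^2 .$$
As in [G], we expand a product that vanishes for $a\neq b$:
$$|A|=\sum_{a,b\in A}\prod_{p\mid u}(1+\chi_p(a-b))\ge\Big(2-\big(1+\tfrac1{2n}\big)^n\Big)|A|^2\ge(2-e^{1/2})|A|^2 .$$
Thus $|A|<3<2\sqrt3\le\Psi(u)$, a contradiction. ∎
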